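\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\essinf}{\operatorname{ess\,inf}}

\title{Exact F{\o}lner tilings of locally compact amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
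\maketitle

\begin{abstract}
We prove that a locally compact group is amenable if and only if it can be partitioned into translates of finitely many sets with any prescribed degree of invariance. This removes the error terms from the quasi tilings of Ornstein and Weiss and extends the existence of exact tilings, due to Downarowicz, Huczek and Zhang for countable groups, to all locally compact groups. Unimodularity is not required. For almost connected groups and for solvable groups, one shape is enough. Further, we show that the tilings can be arranged in a congruent sequence if the group has a compact open subgroup or a uniform lattice, and we exhibit a metabelian Lie group in which no congruent sequence exists.
\end{abstract}

\section{Introduction}

Much of the ergodic theory of amenable groups rests on cutting the group into large pieces with small boundary. In $\RR^d$ one uses cubes. For unimodular amenable groups, {\sc Ornstein} and {\sc Weiss} \cite{OW80,OW87} found a substitute: translates of finitely many F{\o}lner sets which overlap only a little and leave only a small part of the group uncovered. It is natural to ask whether these errors can be avoided, and the problem goes back to their work, cf.\ the introduction of \cite{DHZ19}.

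For countable groups the answer is known. {\sc Weiss} \cite{Wei01} showed that large classes, among them the residually finite amenable groups, can be tiled by a single F{\o}lner set. {\sc Downarowicz}, {\sc Huczek} and {\sc Zhang} \cite{DHZ19} proved that every countable amenable group has exact tilings with finitely many F{\o}lner shapes. Their tilings have entropy zero and form a congruent sequence, i.e.\ each of them refines the next. A version for measure preserving actions is given in \cite{CJKMST18}, and recent progress on tilings with one shape can be found in \cite{CMR26}. For non-discrete groups, exact tilings have been constructed in particular classes, such as compactly generated abelian groups and many homogeneous Lie groups, see the discussion in \cite{PRS21}. To our knowledge, the general case has remained open.

The method of \cite{DHZ19} does not carry over directly. There, the points left out by a quasi tiling are handed to nearby tiles, and the number of shapes stays finite because a finite set has only finitely many subsets. In a connected group the gaps between the tiles vary continuously, and the same procedure yields infinitely many shapes. Moreover, the counting behind quasi tilings uses that right translations preserve the left Haar measure.

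In this paper we solve the problem for all locally compact groups. Our main result, Theorem~\ref{thm:main}, states that amenability is equivalent to the existence of exact tilings with finitely many, arbitrarily invariant shapes. The proof divides the group into three layers: the identity component, a unimodular totally disconnected group, and a countable abelian group which accounts for the modular function. The matching argument is needed only in the middle layer, where it takes place in a locally finite graph. The other two layers can be tiled with one shape.

We then turn to congruent sequences. They exist whenever the group has some tiling of finite local complexity (Theorem~\ref{thm:congruent}). They do not exist in the group $\RR\rtimes_\lambda\ZZ$ if $\lambda$ is transcendental (Theorem~\ref{thm:noncongruent}), so this part of the theorem of \cite{DHZ19} is false for locally compact groups in general. We do not study the entropy of our tilings, and we do not decide whether one shape always suffices, which is open already for countable groups.

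The paper is organized as follows. Section~\ref{sec:prelim} fixes the terminology and lists the classical results that we use. In Section~\ref{sec:ext} we show that tilings pass to group extensions and treat solvable and connected groups. Section~\ref{sec:td} deals with unimodular groups having a compact open subgroup. These results are combined in Section~\ref{sec:main} to prove the main theorem. Congruent sequences are the subject of Section~\ref{sec:congruent}. The proof of a rigidity lemma for tilings of the real line is deferred to the appendix, Section~\ref{sec:appendix}.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, groups are locally compact, second countable and Hausdorff. The countability assumption is removed in Remark~\ref{rem:general}. We write $e$ for the neutral element of $G$, $G^\circ$ for its identity component and $m=m_G$ for a left Haar measure. The modular function is determined by $m(Ac)=\Delta(c)\,m(A)$. We use the notion of boundary from \cite{OW87}.

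\begin{Definition}
Let $K\subseteq G$ be compact and let $T\subseteq G$ be a Borel set. The \emph{$K$-boundary} of $T$ is
\[
\partial_K T:=K^{-1}T\cap K^{-1}(G\setminus T),
\]
the set of all $g$ such that $Kg$ meets both $T$ and its complement. A precompact Borel set $T$ of positive measure is \emph{$(K,\varepsilon)$-invariant} if $m(\partial_KT)\le\varepsilon\, m(T)$.
\end{Definition}

The set $\partial_KT$ is analytic, hence Haar measurable. It grows with $K$, so we may and will assume that $e\in K$. Then
\begin{equation}\label{eq:basic}
K^{-1}T\subseteq T\cup\partial_KT,\qquad\text{and}\qquad Kg\subseteq T\ \text{ for all } g\in K^{-1}T\setminus\partial_KT .
\end{equation}
Since $\partial_K(Tc)=(\partial_KT)c$, right translates of $(K,\varepsilon)$-invariant sets are $(K,\varepsilon)$-invariant, whether or not $G$ is unimodular.

\begin{Definition}
A \emph{tiling} of $G$ is a partition
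\[
G=\bigsqcup_{i=1}^n\ \bigsqcup_{c\in C_i}T_ic ,
\]
where $T_1,\dots,T_n$ are precompact Borel sets of positive measure and $C_i\subseteq G$. The $T_i$ are the \emph{shapes} and the sets $T_ic$ are the \emph{tiles}. We call $G$ \emph{F{\o}lner tileable} if for every compact $K$ and every $\varepsilon>0$ it has a tiling all of whose shapes are $(K,\varepsilon)$-invariant. If this is always possible with $n=1$, then $G$ is \emph{monotileable}.
\end{Definition}

\begin{Remark}
No null set is discarded in this definition. As the tiles are disjoint and have positive measure, there are only countably many. If $K$ is a neighbourhood of $e$, then $\partial_KT$ contains the topological boundary of $T$. Thus the interior of a $(K,\varepsilon)$-invariant tile carries at least the fraction $1-\varepsilon$ of its measure.
\end{Remark}

We will use the following classical facts.

\begin{enumerate}[(F1)]
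\item Closed subgroups and quotients of amenable groups are amenable. If $G$ is amenable, then for every compact $L\ni e$ and every $\eta>0$ there is a compact set $F$ of positive measure with $m(LF\setminus F)\le\eta\,m(F)$. Conversely, $G$ is amenable if for all compact $K$ and $\varepsilon>0$ there is a Borel set $T$ with $0<m(T)<\infty$ and $m(kT\triangle T)\le\varepsilon\,m(T)$ for all $k\in K$. See \cite{EG67,Pat88}.

\item Let $N$ be a closed normal subgroup of $G$ and $Q=G/N$. The quotient map has a Borel section $\sigma:Q\to G$ which maps compact sets to precompact sets \cite[Lemma~1.1]{Mac52}. The map $(q,n)\mapsto\sigma(q)n$ is a Borel isomorphism $Q\times N\to G$. By Weil's formula, it carries $m_Q\otimes m_N$ to a left Haar measure of $G$.

\item A totally disconnected group has a compact open subgroup. An abelian group has an open subgroup of the form $\RR^d\times C$ with $C$ compact \cite{HR63}.

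\item A connected group has a compact normal subgroup whose quotient is a Lie group \cite{MZ55}. A connected amenable Lie group is compact modulo its solvable radical \cite[Chapter~3]{Pat88}.
\end{enumerate}

\section{Tilings of group extensions}\label{sec:ext}

In this section we combine a tiling of a normal subgroup with a tiling of the quotient. The product construction is the usual one. It was used for F{\o}lner sets in connected groups in \cite{Gre73} and for tiles in discrete groups in \cite{Wei01}. What matters for us is that it needs neither a continuous section nor any assumption on the modular functions.

\begin{Proposition}[Extensions]\label{prop:ext}
Let $N$ be a closed normal subgroup of $G$. If $N$ and $G/N$ are F{\o}lner tileable, then so is $G$. If both are monotileable, then so is $G$.
\end{Proposition}

\begin{proof}
Let $\pi:G\to Q=G/N$ be the quotient map and take $\sigma$ as in (F2), with $m$ normalized accordingly. Fix a compact set $K\ni e$ and $0<\varepsilon\le1$, and put $\delta=\varepsilon/4$.

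\begin{enumerate}[(1)]
\item Choose a tiling of $Q$ with $(\pi(K),\delta)$-invariant shapes $F_i$ and center sets $D_i$. Let $E\subseteq Q$ be a compact set containing all the sets $\pi(K)^{-1}F_i$. For $k\in K$ and $q\in E$ we define
\[
\ell(k,q):=\sigma(\pi(k)q)^{-1}\,k\,\sigma(q)\in N .
\]
The closure $L$ of the set of these elements is a compact subset of $N$ containing $e$. Choose a tiling of $N$ with $(L,\delta)$-invariant shapes $B_j$ and center sets $C_j$, and set
\[
T_{ij}:=\sigma(F_i)B_j .
\]
By (F2), this is a precompact Borel set with $m(T_{ij})=m_Q(F_i)\,m_N(B_j)$.

\item The set $\pi^{-1}(F_i)=\sigma(F_i)N$ is the disjoint union of the sets $T_{ij}c$, taken over all $j$ and all $c\in C_j$. Since $\pi^{-1}(F_id)=\pi^{-1}(F_i)\sigma(d)$, we obtain the tiling
\[
G=\bigsqcup_{i,j}\ \bigsqcup_{d\in D_i,\ c\in C_j}T_{ij}\,c\,\sigma(d).
\]
Its number of shapes is the product of the two given numbers.

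\item It remains to check the invariance. We drop the indices and abbreviate $\partial F=\partial_{\pi(K)}F$ and $\partial B=\partial_LB$. Let $g=\sigma(q)n\in\partial_KT$. As $Kg$ meets $T$, we have $q\in\pi(K)^{-1}F\subseteq E$. Therefore
\[
kg=\sigma(\pi(k)q)\,\ell(k,q)\,n\qquad\text{for all }k\in K,
\]
and in particular $n\in L^{-1}B$. By \eqref{eq:basic}, $q\in F\cup\partial F$ and $n\in B\cup\partial B$. If we had both $q\notin\partial F$ and $n\notin\partial B$, then \eqref{eq:basic} would give $\pi(K)q\subseteq F$ and $Ln\subseteq B$. This would imply $Kg\subseteq T$, which is impossible. Hence
\[
\partial_KT\subseteq\sigma(\partial F)(B\cup\partial B)\ \cup\ \sigma(F\cup\partial F)\,\partial B ,
\]
and (F2) yields $m(\partial_KT)\le2\delta(1+\delta)\,m(T)\le\varepsilon\,m(T)$.\qedhere
\end{enumerate}
\end{proof}

\begin{Lemma}\label{lem:open}
Suppose that every compact subset of $G$ lies in an open subgroup which is F{\o}lner tileable, respectively monotileable. Then $G$ has the same property.
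\end{Lemma}

\begin{proof}
Let $K$ be contained in the open subgroup $H$. The measure $m$ restricts to a left Haar measure on $H$, and the $K$-boundary of a subset of $H$ is the same in $H$ and in $G$. So it suffices to translate a tiling of $H$ by representatives of the cosets $Hg$.
\end{proof}

\begin{Corollary}\label{cor:mono}
Compact groups, solvable groups and connected amenable groups are monotileable.
\end{Corollary}

\begin{proof}
A compact group is a tile with empty boundary, and $\ZZ$ and $\RR$ are tiled by long half-open intervals. By Proposition~\ref{prop:ext}, finitely generated discrete abelian groups are monotileable, and by Lemma~\ref{lem:open} so are all countable discrete abelian groups. By (F3), any abelian group is an extension of such a group by some $\RR^d\times C$, so Proposition~\ref{prop:ext} applies again. In a solvable group, the closures of the terms of the derived series form a finite normal series with abelian quotients. Finally, by (F1) and (F4), a connected amenable group has a normal series whose three quotients are compact, solvable and compact.
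\end{proof}

\section{Unimodular groups with a compact open subgroup}\label{sec:td}

This section treats the one layer in which there is no algebraic structure to exploit. We follow the scheme of \cite{DHZ19}: we first find disjoint invariant sets covering most of every large window, and then distribute the remaining points by the marriage theorem. The group is replaced by a graph on a coset space, and sums over the group are replaced by Haar integrals. The first step uses a greedy cutting argument, as is familiar from proofs of hyperfiniteness (cf.\ \cite{CFW81}), so no quasi tiling theorem has to be quoted.

Throughout this section, $G$ is unimodular and amenable, $U$ is a compact open subgroup, and $m(U)=1$. Let $V$ be the countable set of cosets $Ug$, on which $G$ acts transitively from the right. We identify a subset of $V$ with the union of its cosets. By unimodularity, the cardinality $|A|$ of a finite set $A\subseteq V$ equals $m(A)$.

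Fix a compact set $K\ni e$. After enlarging it, we may assume that $K=K^{-1}=UKU$. We join distinct cosets $Ua$ and $Ub$ by an edge if $b\in Ka$. This defines a $G$-invariant graph on $V$, regular of degree $D=m(K)-1$. For finite $A\subseteq V$, let $\cut(A)$ be the number of edges with exactly one endpoint in $A$. The set $\partial_KA$ consists of the endpoints of these edges, so
\begin{equation}\label{eq:cut}
m(\partial_KA)\le2\cut(A)\qquad\text{and}\qquad\cut(A)\le D\,|KA\setminus A| .
\end{equation}

If $L=ULU$ is compact and contains $K$, and if $F$ is given by (F1), then $A=UF$ satisfies $LA=LF$. Thus for every $\eta>0$ there is a non-empty finite set $A\subseteq V$ with
\begin{equation}\label{eq:folner}
|LA\setminus A|\le\eta\,|A|\qquad\text{and}\qquad\cut(A)\le D\eta\,|A| .
\end{equation}

For $x=Ua$ and $y=Ub$, the set $\{g : xg^{-1}=y\}=b^{-1}Ua$ has measure one. Hence every finitely supported function $h$ on $V$ satisfies
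\begin{equation}\label{eq:avg}
\int_Gh(xg^{-1})\,dg=\sum_{y\in V}h(y)\qquad(x\in V).
\end{equation}
In particular, for all finite $A,F\subseteq V$,
\begin{equation}\label{eq:avg2}
\int_G|A\cap Fg|\,dg=|A|\,|F| .
\end{equation}

\begin{Lemma}\label{lem:cutting}
Let $F\subseteq V$ be finite and non-empty with $\cut(F)\le\eta\,|F|$. Then every finite set $W\subseteq V$ has a partition into sets $P$, each contained in a right translate of $F$, such that
\[
\sum_P\cut(P)\le2\eta\,|W|+\cut(W).
\]
\end{Lemma}

\begin{proof}
For $y\in F$, let $h(y)$ be the number of neighbours of $y$ outside $F$, and put $h=0$ elsewhere. Let $A\subseteq V$ be finite and non-empty. The number $b(g)$ of edges between $A\cap Fg$ and $A\setminus Fg$ is at most $\sum_{x\in A}h(xg^{-1})$. By \eqref{eq:avg} and \eqref{eq:avg2},
\[
\int_Gb(g)\,dg\le|A|\cut(F)\le\eta\int_G|A\cap Fg|\,dg .
\]
So there is some $g$ with $A\cap Fg\ne\emptyset$ and $b(g)\le\eta\,|A\cap Fg|$. Starting from $A=W$, we remove such a piece and repeat until nothing is left. At most $\eta|W|$ edges join different pieces, and each of them is counted twice in the sum.
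\end{proof}

\begin{Theorem}\label{thm:td}
Every unimodular amenable group with a compact open subgroup is F{\o}lner tileable.
\end{Theorem}

\begin{proof}
Let $K$ be as above and let $\varepsilon>0$. If the graph has a finite component, then $K$ generates a compact open subgroup. Its cosets tile $G$ and have empty $K$-boundary. So we may assume that $\cut(P)\ge1$ for every non-empty finite $P\subseteq V$. Choose $0<\delta\le1/20$ with $2(1+6D)\delta\le\varepsilon$. We proceed in four steps.

\begin{enumerate}[(1)]
\item By \eqref{eq:folner}, there is a non-empty finite set $F\subseteq V$ with $\cut(F)\le\delta^2|F|$. We call a non-empty set $P\subseteq V$ \emph{good} if it lies in a right translate of $F$ and $\cut(P)\le\delta|P|$. Good sets satisfy $\delta|P|\ge1$. With $R=FF^{-1}$, a good set containing a vertex $x$ lies in $Rx$. In particular, each vertex belongs to only finitely many good sets.

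Using \eqref{eq:folner} again, we fix a non-empty finite set $W\subseteq V$ with
\begin{equation}\label{eq:W}
\cut(W)\le\delta^2|W|\qquad\text{and}\qquad|RW\setminus W|\le\delta|W| .
\end{equation}
In the partition of $W$ given by Lemma~\ref{lem:cutting}, we have $\sum_P\cut(P)\le3\delta^2|W|$. So the pieces which are not good cover at most $3\delta|W|$ vertices. Consequently, every right translate $Wg$ contains disjoint good sets covering at least $(1-3\delta)|W|$ vertices.

\item Let $V_1\subseteq V_2\subseteq\dots$ be finite sets exhausting $V$. Among the families of disjoint good subsets of $V_n$, let $\cP_n$ be one which covers as many vertices as possible, and let $Z_n\subseteq V$ be the set of uncovered vertices. Suppose that $RWg\subseteq V_n$. The members of $\cP_n$ meeting $Wg$ lie in $RWg$, so by \eqref{eq:W} they cover at most $|W|-|Z_n\cap Wg|+\delta|W|$ vertices. They can be replaced by the good subsets of $Wg$ from step (1). Maximality therefore gives $|Z_n\cap Wg|\le4\delta|W|$.

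There are countably many good sets. After passing to a subsequence, each of them belongs either to all but finitely many $\cP_n$ or to only finitely many. The sets of the first kind form a disjoint family $\cP$. Its uncovered set $Z$ agrees with $Z_n$ on any given finite set once $n$ is large. Hence
\begin{equation}\label{eq:density}
|Z\cap Wg|\le4\delta|W|\qquad\text{for all }g\in G.
\end{equation}

\item We say that $P\in\cP$ is \emph{available} to $z\in Z$ if some right translate of $W$ contains $z$ and meets $P$. Only finitely many sets are available to a given $z$. Let $Z_0\subseteq Z$ be finite, and put
\[
\Omega:=\{g\in G : Wg\cap Z_0\ne\emptyset\},\qquad Y:=\bigcup_{g\in\Omega}Wg\setminus Z .
\]
The set $Y$ is finite. From \eqref{eq:avg2} and \eqref{eq:density} we get
\[
|Z_0|\,|W|\le4\delta|W|\,m(\Omega)\qquad\text{and}\qquad|Y|\,|W|\ge(1-4\delta)|W|\,m(\Omega),
\]
so $|Z_0|\le5\delta|Y|$. The members of $\cP$ which are available to some point of $Z_0$ cover $Y$. If we give each $P$ the capacity $\lceil5\delta|P|\rceil\le6\delta|P|$, their total capacity is thus at least $|Z_0|$. The marriage theorem for families of finite sets \cite{Hal48} now assigns to every $z\in Z$ an available set, in such a way that no capacity is exceeded.

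\item Let $P^*$ consist of $P$ and the vertices assigned to it. The sets $P^*$ partition $G$. By \eqref{eq:cut},
\[
m(\partial_KP^*)\le2\bigl(\cut(P)+6\delta D|P|\bigr)\le2(1+6D)\delta\,|P|\le\varepsilon\,m(P^*).
\]
If $Ua$ is a vertex of $P$, then $P^*a^{-1}$ is a union of cosets contained in the compact set $WW^{-1}R$. There are only finitely many such unions, so the partition has finitely many shapes.\qedhere
\end{enumerate}
\end{proof}

\section{The tiling theorem}\label{sec:main}

We now put the layers together. For a group $G$, let $G^\flat$ denote the kernel of the modular function of $G/G^\circ$.

\begin{Theorem}[Exact tiling theorem]\label{thm:main}
For a locally compact, second countable group $G$, the following are equivalent.
\begin{enumerate}[(i)]
\item $G$ is amenable.
\item For every compact $K\subseteq G$ and every $\varepsilon>0$, the group $G$ is the disjoint union of right translates of finitely many $(K,\varepsilon)$-invariant sets.
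\end{enumerate}
If $G$ is amenable and $G^\flat$ is monotileable, then one set suffices in (ii). One set also suffices if $G$ is solvable, or if $G$ is amenable and $G/G^\circ$ is compact.
\end{Theorem}

\begin{proof}
Assume (ii). If $K$ is symmetric and contains $e$, then $kT\triangle T\subseteq\partial_KT$ for all $k\in K$. So (i) follows from (F1).

Assume (i). The group $Q=G/G^\circ$ is amenable and totally disconnected, so it has a compact open subgroup $U$. The modular function of $Q$ is trivial on $U$. Hence its kernel $G^\flat$ is an open normal subgroup of $Q$ containing $U$, and $Q/G^\flat$ is a countable discrete abelian group. The modular function of an open subgroup is the restriction of that of the ambient group, so $G^\flat$ is unimodular. By Theorem~\ref{thm:td}, it is F{\o}lner tileable. By Corollary~\ref{cor:mono}, the groups $Q/G^\flat$ and $G^\circ$ are monotileable. Applying Proposition~\ref{prop:ext} first to $G^\flat\subseteq Q$ and then to $G^\circ\subseteq G$, we obtain (ii).

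The same two applications show that $G$ is monotileable if $G^\flat$ is. This covers the case of compact $G/G^\circ$. The solvable case is part of Corollary~\ref{cor:mono}.
\end{proof}

\begin{Remark}\label{rem:general}
The equivalence of (i) and (ii) holds for all locally compact Hausdorff groups. Let $G$ be amenable and $K$ compact. Then $K$ lies in a compactly generated open subgroup $H$. By the Kakutani--Kodaira theorem \cite[Theorem~8.7]{HR63}, $H$ has a compact normal subgroup $C$ such that $H/C$ is second countable. The quotient map $\pi$ is proper, it carries Haar measure to Haar measure, and $\partial_K\pi^{-1}(T)=\pi^{-1}(\partial_{\pi(K)}T)$. So a tiling of $H/C$ with $(\pi(K),\varepsilon)$-invariant shapes lifts to a tiling of $H$ with $(K,\varepsilon)$-invariant shapes. We extend it to $G$ as in Lemma~\ref{lem:open}. The proof of the converse is unchanged.
\end{Remark}

\section{Congruent sequences of tilings}\label{sec:congruent}

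In this section we ask whether tilings of increasing invariance can be nested. We first give a sufficient condition, and then show by an example that some condition is needed.

\begin{Definition}
A tiling $\cS$ is \emph{coarser} than a tiling $\cT$ if every tile of $\cS$ is a union of tiles of $\cT$. A \emph{congruent F{\o}lner sequence} is a sequence $(\cT_n)$ of tilings such that $\cT_{n+1}$ is coarser than $\cT_n$ for all $n$, and such that for all $K$ and $\varepsilon$, the shapes of $\cT_n$ are $(K,\varepsilon)$-invariant once $n$ is large.
\end{Definition}

\begin{Definition}
A tiling has \emph{finite local complexity} if for every compact set $R$, the unions of tiles which are contained in some right translate of $R$ fall into finitely many classes under right translation.
\end{Definition}

\begin{Example}\label{ex:flc}
The cosets of a compact open subgroup form a tiling of finite local complexity. So do the translates of a precompact Borel fundamental domain of a uniform lattice. A tiling which is coarser than one of finite local complexity has this property too.
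\end{Example}

The proof of the next theorem uses the regrouping of tiles from \cite{DHZ19}.

\begin{Theorem}\label{thm:congruent}
An amenable group which has a tiling of finite local complexity has a congruent F{\o}lner sequence. In particular, this holds for all amenable groups with a compact open subgroup or a uniform lattice.
\end{Theorem}

\begin{proof}
Let $\cT$ have finite local complexity, and let $K\ni e$ and $\varepsilon>0$ be given. It suffices to find a coarser tiling with $(K,\varepsilon)$-invariant shapes. By Example~\ref{ex:flc}, the construction can then be iterated along an exhaustion of $G$ by compact sets.

Choose a compact symmetric set $R$ with $PP^{-1}\subseteq R$ for all tiles $P$ of $\cT$, and choose a point $x_P$ in each $P$. Put $L=RK$ and $\delta=\varepsilon/(1+\varepsilon)$. Theorem~\ref{thm:main} provides a tiling $\cS$ with $(L,\delta)$-invariant shapes. For a tile $T$ of $\cS$, let $T^*$ be the union of all $P$ with $x_P\in T$. The sets $T^*$ partition $G$.

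If $g\in P$, then $x_P\in Rg$. Hence $T\setminus T^*\subseteq\partial_RT\subseteq\partial_LT$. For the same reason, $Lg\subseteq T$ implies $Kg\subseteq T^*$, and $Lg\cap T=\emptyset$ implies $Kg\cap T^*=\emptyset$. So $\partial_KT^*\subseteq\partial_LT$, and
\[
m(\partial_KT^*)\le\delta\,m(T)\le\frac{\delta}{1-\delta}\,m(T^*)=\varepsilon\,m(T^*).
\]
Finally, $T^*\subseteq RT$ lies in a right translate of a fixed compact set. By finite local complexity, only finitely many shapes occur.
\end{proof}

The counterexample rests on the rigidity of tilings of the real line. Results of this kind go back to {\sc Lagarias} and {\sc Wang} \cite{LW96}. We need a version for several arbitrary measurable sets.

\begin{Lemma}\label{lem:line}
Let $A_1,\dots,A_n\subseteq\RR$ be bounded measurable sets of positive measure. There is a finite-dimensional $\QQ$-subspace $X$ of $\RR$ with the following property. Whenever countably many translates of the $A_i$ partition $\RR$ up to null sets, any two of these translates $A,A'$ satisfy
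\[
\essinf A-\essinf A'\in X .
\]
\end{Lemma}

\begin{proof}
See Section~\ref{sec:appendix}.
\end{proof}

For $\lambda>1$, let $G_\lambda=\RR\rtimes_\lambda\ZZ$ be the metabelian Lie group with multiplication
\[
(x,j)(y,k)=(x+\lambda^jy,\ j+k).
\]
It is monotileable by Theorem~\ref{thm:main}.

\begin{Theorem}\label{thm:noncongruent}
Let $\lambda>1$ be transcendental and put $K=\{(0,0),(0,1)\}$. For every tiling $\cT$ of $G_\lambda$ there is an $\varepsilon>0$ such that no tiling with $(K,\varepsilon)$-invariant shapes is coarser than $\cT$. In particular, $G_\lambda$ has no congruent F{\o}lner sequence.
\end{Theorem}

\begin{proof}
For $T\subseteq G_\lambda$, we call $T_j:=\{x:(x,j)\in T\}$ the \emph{slice} of $T$ at height $j$. The slices of a right translate are
\begin{equation}\label{eq:slice}
\bigl(T(y,k)\bigr)_{j+k}=T_j+\lambda^jy .
\end{equation}
The shapes of $\cT$ have only finitely many slices of positive measure. By \eqref{eq:slice}, the tiles of $\cT$ induce at each height a partition of $\RR$, up to a null set, into translates of these slices. Let $X$ be the space given for them by Lemma~\ref{lem:line}, and put $\varepsilon=1/(\dim X+1)$. Suppose that $\cS$ is coarser than $\cT$ and has $(K,\varepsilon)$-invariant shapes. Let $S$ be one of its shapes.

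\begin{enumerate}[(1)]
\item Let $J$ be the set of heights at which $S$ has a slice of positive measure, and put $a_j=m(S_j\times\{j\})$. Left multiplication by $(0,1)$ preserves $m$ and raises the height by one. So the points of $S$ at height $j$ which it moves out of $S$ have measure at least $a_j-a_{j+1}$. These points lie in $\partial_KS$. Since $a_j=0$ for large $j$, we obtain
\[
\varepsilon\,m(S)\ge\sum_j\max\{a_j-a_{j+1},0\}\ge\max_ja_j\ge\frac{m(S)}{|J|}.
\]
Thus $|J|>\dim X$.

\item Let $S(y,k)$ and $S(y',k)$ be tiles of $\cS$ with the same $k$, and let $j\in J$. Up to a null set, the slice of $S(y,k)$ at height $j+k$ is a finite union of slices of positive measure of tiles of $\cT$. Its essential infimum, which is $\essinf S_j+\lambda^jy$, is therefore the essential infimum of one of them. The same holds for $y'$, and Lemma~\ref{lem:line} gives
\[
\lambda^j(y-y')\in X\qquad\text{for all }j\in J .
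\]
If $y\ne y'$, these $|J|$ numbers are linearly independent over $\QQ$, because $\lambda$ is transcendental. By step (1), we must have $y=y'$.

\item So for each shape $S$ and each $k$, there is at most one tile of the form $S(y,k)$. It follows that only finitely many tiles of $\cS$ meet $\RR\times\{0\}$. As they are precompact, they cannot cover this set, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{Remark}
The group $G_\lambda$ is not unimodular. We do not know whether every unimodular amenable group has a congruent F{\o}lner sequence.
\end{Remark}

\section{Appendix}\label{sec:appendix}

We supply the proof of Lemma~\ref{lem:line}. The idea is that a tiling of the line admits no infinitesimal deformation other than a global translation.

\begin{proof}[Proof of Lemma~\ref{lem:line}]
After translating the $A_i$ and removing null sets, we may assume that $\essinf A_i=0$ and $A_i\subseteq[0,d]$ for all $i$. We call $t$ the \emph{position} of $A_i+t$. Let $E$ be the set of all numbers in $[-d,d]$ which occur as the difference of two positions in some partition. In any partition, the positions form a discrete set in which consecutive points are at most $d$ apart. So it suffices to show that $E$ is finite, and to let $X$ be its span over $\QQ$.

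Suppose that $E$ is infinite. Then there is a sequence of partitions, indexed by $\nu$, each having one member at position $0$ and another at a position in $[-d,d]$, where the latter positions are pairwise distinct. The number of members with position in $[-4d,4d]$ is bounded uniformly in $\nu$, and these members cover $I=(-3d,4d)$ up to a null set. After passing to a subsequence, we can list them as
\[
B_a+t_a^\nu\qquad(1\le a\le M),
\]
where $M$ and $B_a\in\{A_1,\dots,A_n\}$ do not depend on $\nu$, and where $t_a^\nu\to t_a$. We arrange that $t_1^\nu=0$, and that the $t_2^\nu\in[-d,d]$ are pairwise distinct and different from $t_2$. Since translation is continuous in $L^1$, the sets $B_a+t_a$ also partition $I$ up to null sets.

Let $\Sigma_a$ be the essential support of $B_a+t_a$. The components of the open sets $\RR\setminus\Sigma_a$ have countably many endpoints. Choose an open interval $I'$ with $[-d,2d]\subseteq I'$ and $\overline{I'}\subseteq I$ whose endpoints are not among them. Then for each $a$, either $B_a+t_a$ meets $I'$ in a set of positive measure, or $\Sigma_a$ is disjoint from $\overline{I'}$. Let $\mathcal A$ be the set of indices of the first kind. It contains $1$ and $2$, and for large $\nu$ the sets $B_a+t_a^\nu$ with $a\notin\mathcal A$ meet $I'$ only in null sets.

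Put $\delta_\nu=\max_{a\in\mathcal A}|t_a^\nu-t_a|$. These numbers are positive and tend to zero. Along a further subsequence, the quotients $(t_a^\nu-t_a)/\delta_\nu$ converge to numbers $v_a$ for $a\in\mathcal A$, with
\begin{equation}\label{eq:v}
v_1=0\qquad\text{and}\qquad\max_{a\in\mathcal A}|v_a|=1 .
\end{equation}
For $\psi\in C_c^\infty(I')$ and large $\nu$, we have
\[
\sum_{a\in\mathcal A}\int_{B_a}\bigl(\psi(x+t_a^\nu)-\psi(x+t_a)\bigr)\,dx=\int\psi-\int\psi=0 .
\]
Dividing by $\delta_\nu$ and letting $\nu\to\infty$, we arrive at
\[
\int\psi'(x)\sum_{a\in\mathcal A}v_a\,\one_{B_a+t_a}(x)\,dx=0 .
\]
Hence the function $\sum_{a\in\mathcal A}v_a\one_{B_a+t_a}$ is almost everywhere constant on $I'$. The sets $B_a+t_a$ with $a\in\mathcal A$ are essentially disjoint there, and each of them meets $I'$ in positive measure. So all the $v_a$ are equal, which contradicts \eqref{eq:v}.
\end{proof}

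\end{document}
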